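# Schubert cycles solve the homological Plateau problem in quaternionic Grassmannians and in Sp(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the least volume of every homology class, with coefficients in $\mathbb Z$, $\mathbb Z/\nu$ or $\mathbb R$, in every quaternionic Grassmannian and every compact symplectic group. Over $\mathbb Z$ and $\mathbb Z/2$ we also find all minimizers: they are sums of translates of Schubert varieties. In particular, $Sp(k)\subset Sp(n)$ and all quaternionic sub-Grassmannians are minimizing, uniquely up to isometry. The latter proves the quaternionic case of a 1993 conjecture of Lê. We also prove her conjecture over $\mathbb R$ and $\mathbb C$ for all sub-Grassmannians of aspect ratio at least 4.

## 1. Introduction

Let $M$ be a closed Riemannian manifold and let $\Lambda$ be $\mathbb Z$, $\mathbb Z/\nu$ or $\mathbb R$. For $a\in H_d(M;\Lambda)$, let $\|a\|$ be the least mass $\mathbf M$ of a cycle representing $a$. Cycles are rectifiable for $\mathbb Z$ and $\mathbb Z/\nu$, and are normal currents for $\mathbb R$. The absolute value on $\mathbb Z/\nu$ is the distance to $\nu\mathbb Z$. Minimizers exist [F1, F3], but they are hard to identify even in symmetric spaces.

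### Previous results

- **Kähler manifolds and rank one.** Complex subvarieties minimize over $\mathbb Z$ [F1]. Berger [Be] treated $\mathbb HP^k\subset \mathbb HP^n$ and $\mathbb OP^1\subset\mathbb OP^2$. Stability in rank one was settled by Lawson–Simons [LS] and Ohnita [Oh].
- **Grassmannians.** Gluck–Morgan–Ziller [GMZ] and Tasaki [T2] calibrated $G_k(\mathbb F^{k+m})\subset G_p(\mathbb F^{p+m})$, respectively for oriented real planes with $m$ even and for $\mathbb F=\mathbb H$. Lê [Le] proved minimality of these inclusions mod 2 for $\mathbb F=\mathbb R,\mathbb C,\mathbb H$. In all these results only one of the two parameters grows. Lê conjectured [Le, §4] that every sub-Grassmannian $G_k(\mathbb F^{k+m})\subset G_p(\mathbb F^{p+q})$, with $k\le p$ and $m\le q$, minimizes mod 2. Four-dimensional cycles in real Grassmannians are studied in [GMM].
- **Simple Lie groups.** Minimizers are known in dimension 3 and codimension 3, from the Cartan form and its Hodge dual [Da, T1, OT]. Hitchin [Hi] discusses which planes the higher invariant forms calibrate.

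For finite coefficients no general method replaces calibrations; see [Li].

### New results

The Schubert varieties of $G_p(\mathbb H^{p+q})$ are indexed by partitions $\lambda$ in a $p\times q$ box:
$$X_\lambda=\{E:\ \dim (E\cap \mathbb H^{\,i+\lambda_{p+1-i}})\ge i\ \text{ for all } i\},\qquad \dim X_\lambda=4|\lambda|.$$
Those of $Sp(n)$ are indexed by subsets $I\subset\{1,\dots,n\}$:
$$X_I=\{g:\ \operatorname{rank}\,(g-1)|_{\langle e_j,\dots,e_n\rangle}\le\#\{i\in I: i\ge j\}\ \text{ for all } j\},\qquad \dim X_I=\sum_{i\in I}(4i-1).$$
In $\mathbb OP^2$ they are a point, a line and the plane. In $S^n$ they are a point and the sphere. In a product they are products. In every case their classes form a basis of homology.

**Theorem A.** *Let $M$ be $G_p(\mathbb H^{p+q})$, $Sp(n)$, $\mathbb OP^2$ or $S^n$ (with $n\ge3$ for spheres), with a symmetric metric, or any Riemannian product of such spaces. For $\Lambda=\mathbb Z,\ \mathbb Z/\nu,\ \mathbb R$, every $d$, and all $a_w\in\Lambda$,*
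$$\Big\|\sum_{\dim X_w=d} a_w[X_w]\Big\|=\sum_{\dim X_w=d} |a_w|\operatorname{vol}(X_w).$$

The volumes are explicit. With the metrics $|X|^2=\operatorname{tr}X^*X$,
$$\operatorname{vol}X_\lambda=\prod_{h}\frac{\pi^2}{2h(2h+1)},\qquad 
\operatorname{vol}X_I=\prod_{i\in I}\Bigg[\frac{8\pi^{3/2}\,\Gamma(2i-\frac12)}{(2i)!}\prod_{j=1}^{i-1}\frac{64\pi^2}{s_{ij}(s_{ij}+1)}\Bigg].\tag{1}$$
Here $h$ runs over the hook lengths of $\lambda$. We put $s_{ij}=2(i+j)-1$ if $j\in I$, and $s_{ij}=2(i-j)$ otherwise.

**Theorem B.** *Let $M=G_p(\mathbb H^{p+q})$ or $Sp(n)$, and let $\Lambda=\mathbb Z$ or $\mathbb Z/2$. The minimizers in the class $\sum a_w[X_w]$ are exactly the cycles*
$$\sum_w \operatorname{sign}(a_w)\sum_{j=1}^{|a_w|}k_{w,j}X_w,$$
*where the $k_{w,j}$ lie in the identity component of the isometry group. Signs are omitted mod 2.*

**Corollary.**

1. *Every sub-Grassmannian $G_k(\mathbb H^{k+m})\subset G_p(\mathbb H^{p+q})$ and every standard subgroup $Sp(k)\subset Sp(n)$ is minimizing over $\mathbb Z$, $\mathbb R$ and every $\mathbb Z/\nu$. Over $\mathbb Z$ and $\mathbb Z/2$ it is the only minimizer in its class, up to isometry.*
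2. *On the spaces of Theorem A, every invariant $d$-form $\varphi$ has comass $\max_{\dim X_w=d}\big|\int_{X_w}\varphi\big|/\operatorname{vol}X_w$. In particular, every Schubert variety is calibrated.*

To my knowledge, Theorem A is the first determination of the least volume of all homology classes in irreducible symmetric spaces of arbitrary rank.

Its analogue for complex Grassmannians is false. In $G_2(\mathbb C^4)$, the sphere $\mathbb HP^1$ has volume $2\pi^2/3$ and represents the difference of two Schubert planes, each of volume $\pi^2/2$. A different argument gives the following.

**Theorem C.** *Let $\mathbb F=\mathbb R$ or $\mathbb C$, and suppose $k\ge4m$ or $m\ge4k$. Then $G_k(\mathbb F^{k+m})\subset G_p(\mathbb F^{p+q})$ is minimizing mod 2 for all $p\ge k$ and $q\ge m$.*

I do not settle the remaining real and complex cases of Lê's conjecture.

### Method

A noncompact semisimple group $G$ acts on $M$. We show that $g\mapsto\mathbf M(g_*T)$ is superharmonic on the symmetric space of $G$, for every rectifiable cycle $T$. If $T$ is minimizing, the maximum principle makes this function constant. We can then degenerate $T$ onto the Schubert cells without increasing its mass.

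The Laplacian here is the averaged second variation of Lawson and Simons [LS], computed for projective spaces in [Oh, LL]. Pushing cycles onto Morse cells is in the spirit of Harvey and Lawson [HL].

## 2. The setting

Each irreducible factor in Theorem A is a flag manifold $G/P$. The group $G$ is connected and simple, and its Lie algebra is graded:
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1 .$$
The stabilizer of the base point $o$ is $P=L\exp\mathfrak g_1$, where $\operatorname{Lie}L=\mathfrak g_0$. Put $\mathfrak v=\mathfrak g_{-1}=T_oM$. The group $\exp\mathfrak g_1$ acts trivially on $T_oM$.

Choose a Cartan involution $\vartheta$ with $\vartheta\mathfrak g_j=\mathfrak g_{-j}$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $(\,,)$ be the multiple of the Killing form for which $\langle x,y\rangle=-(x,\vartheta y)$ is the given metric on $\mathfrak v$. The maximal compact subgroup $K$ acts transitively by isometries, and $K\cap L$ is irreducible on $\mathfrak v$.

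The $L$-module $S^2\mathfrak v_{\mathbb C}$ has exactly two irreducible summands: the Cartan square $\mathcal F_{\mathbb C}$ and one other, $\mathcal E_{\mathbb C}$.

| $M$ | $G$ | $\mathfrak v_{\mathbb C}$ | $\mathcal F_{\mathbb C}$ | contained in $\bigwedge^2\mathfrak v_{\mathbb C}$ | $\mathcal E_{\mathbb C}$ |
|---|---|---|---|---|---|
| $G_p(\mathbb H^{p+q})$ | $SL(p+q,\mathbb H)$ | $\mathbb C^{2p}\otimes\mathbb C^{2q}$ | $S^2\otimes S^2$ | $S^2\otimes\bigwedge^2$ | $\bigwedge^2\otimes\bigwedge^2$ |
| $Sp(n)$ | $Sp(n,n)$ | $S^2\mathbb C^{2n}$ | $S^4$ | $S_{(3,1)}$ | $S_{(2,2)}$ |
| $\mathbb OP^2$ | $E_{6(-26)}$ | $\mathbf{16}$ of $\mathfrak{so}_{10}$ | $\mathbf{126}$ | $\mathbf{120}$ | $\mathbf{10}$ |
| $S^n$ | $SO_0(n+1,1)$ | $\mathbb C^n$ | $S^2_0$ | $\bigwedge^2$ | $\mathbb C$ |

Here $Sp(n)$ is identified, by taking graphs, with the space of maximal isotropic subspaces of $\mathbb H^{n,n}$.

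Identify $S^2\mathfrak v$ with the symmetric endomorphisms of $\mathfrak v$. The table gives two facts.

**(R1)** The Casimir eigenvalue of $\mathfrak g_0$ strictly decreases along the last three columns, because the highest weights do.

**(R2)** The identity $I$ belongs to $\mathcal E$. Indeed, $\mathcal F$ has no nonzero vector fixed by $Sp(p)\times Sp(q)$, $Sp(n)$, $Spin(9)$ or $SO(n)$, respectively.

For a Riemannian product, take the product of the groups.

We also use the following standard facts [DKV]. Let $G=KAN$ with $AN\subset P$, and put $\bar N=\vartheta N$. The group $A$ has finitely many fixed points $x_w\in M$. The orbits $C_w=Nx_w$ form a semialgebraic cell decomposition, with closures $X_w$ and dimensions $d_w$. The orbits $C^w=\bar Nx_w$ also partition $M$, and $C^w$ has codimension $d_w$.

Let $a_t$ be a one-parameter subgroup generated by an element of the open positive chamber. It acts as a Morse–Smale gradient flow, with unstable manifolds $C_w$ and stable manifolds $C^w$. In particular, $d_w$ strictly decreases along connecting orbits.

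In our spaces the number of cells equals the total Betti number. So the cellular differential vanishes, and the oriented $X_w$ are integral cycles forming a basis of homology for every $\Lambda$. Write $M_d$ for the $d$-skeleton.

## 3. Mass is superharmonic

For a nonzero simple $d$-vector $\xi$ tangent to $M$, define
$$u_\xi(g)=|g_*\xi|.$$
This is a smooth function on the symmetric space $K\backslash G$. The Laplacian of that space is
$$\Delta f(g)=\sum_X\frac{d^2}{dt^2}\Big|_{t=0} f(e^{tX}g),$$
where $X$ runs over an orthonormal basis of $\mathfrak p$. Let $\Pi_V$ denote orthogonal projection onto a subspace $V\subset\mathfrak v$.

**Proposition 1.** *For $M$ as in Theorem A, $\Delta u_\xi\le0$ everywhere. If $M$ is irreducible and $\xi$ spans $V\subset\mathfrak v$, then $\Delta u_\xi(e)=0$ if and only if $\Pi_V\in\mathcal E$.*

**Proof.** We have $u_\xi(hg)=u_{g_*\xi}(h)$, and $K$ is transitive on $M$. So it suffices to work at $g=e$, with $\xi$ a unit vector at $o$. Write $\Pi=\Pi_V=\sum_a x_a\otimes x_a$. Assume first that $M$ is irreducible.

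Since $u=u_\xi$ is constant on $K$, we have $\Delta u(e)=\Omega u(e)$, where $\Omega$ is the Casimir element acting by left-invariant differentiation. Let $H$, $Y$ and $E_j$ run over orthonormal bases of $\mathfrak p\cap\mathfrak g_0$, $\mathfrak k\cap\mathfrak g_0$ and $\mathfrak v$. Put $F_j=-\vartheta E_j\in\mathfrak g_1$. Then
$$\Omega=\sum H^2-\sum Y^2+2\sum E_jF_j+Z,\qquad Z=\sum[F_j,E_j]\in\mathfrak p\cap\mathfrak g_0 .$$
Now $F_ju\equiv0$, because $\exp\mathfrak g_1$ fixes $\xi$. Also $Y^2u(e)=0$. Regard $\mathfrak g_0$ as acting on $\mathfrak v$. Expanding $u(e^{tH})=\det(\Pi e^{2tH}|_V)^{1/2}$ gives
$$H^2u(e)=(\operatorname{tr}\Pi H)^2+2\operatorname{tr}(\Pi H^2)-2\operatorname{tr}(\Pi H\Pi H),\qquad Zu(e)=\operatorname{tr}\Pi Z .$$
The symmetric operator $2\sum H^2+Z$ on $\mathfrak v$ commutes with $K\cap L$, so it is a scalar $c$. Hence
$$\Delta u(e)=c\operatorname{tr}\Pi+\sum_H\big[(\operatorname{tr}\Pi H)^2-2\operatorname{tr}(\Pi H\Pi H)\big].\tag{2}$$

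Consider the symmetric operator $\Theta=\sum H\otimes H-\sum Y\otimes Y$ on $\mathfrak v\otimes\mathfrak v$. For $D\in\mathfrak g_0$ we have $\langle Dx,y\rangle=-(D,[x,\vartheta y])$. Therefore
$$r(x,y,z,w):=\langle\Theta(x\otimes z),y\otimes w\rangle=\big([[x,\vartheta y],z],\vartheta w\big).$$
By the Jacobi identity and $[\mathfrak v,\mathfrak v]=0$, this is symmetric in $x$ and $z$. So $\Theta$ vanishes on $\bigwedge^2\mathfrak v$.

Since each $H$ is symmetric and each $Y$ is skew,
$$\sum_H(\operatorname{tr}\Pi H)^2=\sum_{a,b}r(x_b,x_b,x_a,x_a),$$
$$2\sum_H\operatorname{tr}(\Pi H\Pi H)=\sum_{a,b}\big[r(x_a,x_b,x_a,x_b)+r(x_a,x_b,x_b,x_a)\big].$$
The last term equals $r(x_b,x_b,x_a,x_a)$, by the symmetry of $r$. Thus (2) becomes
$$\Delta u(e)=c\operatorname{tr}\Pi-\langle\Theta\Pi,\Pi\rangle.\tag{3}$$

Up to an additive constant, $2\Theta$ is the Casimir operator of $\mathfrak g_0$ on $\mathfrak v\otimes\mathfrak v$. By (R1), its eigenvalues on $\mathcal F$ and $\mathcal E$ satisfy $c_{\mathcal F}>0>c_{\mathcal E}$.

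To find $c$, take $V=\mathfrak v$. Then $\int_K|g_*k_*\xi|\,dk=1$ for all $g$, because $g$ is a diffeomorphism of $M$. So $\Delta u(e)=0$ in this case, and (3) and (R2) give $c=c_{\mathcal E}$. For general $V$ we conclude that
$$\Delta u(e)=c_{\mathcal E}\,(\operatorname{tr}\Pi-\operatorname{tr}\Pi^2)-(c_{\mathcal F}-c_{\mathcal E})\operatorname{dist}(\Pi,\mathcal E)^2.\tag{4}$$
Since $\Pi^2=\Pi$, this proves both assertions.

For a product, $\Omega$ is a sum over the factors. The computation for the $i$-th factor is unchanged, with each $x_a$ replaced by its $i$-th component. Its contribution is (4) with $\Pi$ replaced by the diagonal block $\Pi_i$. Since $0\le\Pi_i\le I$ and $c_{\mathcal E}<0$, both terms are nonpositive. ∎

## 4. Proof of Theorem A

Let $\Lambda=\mathbb Z$ or $\mathbb Z/\nu$. We use these standard facts about rectifiable cycles ([F1, §§4.1, 4.2, 4.4] and [DH]).

- Cycles of bounded mass in a fixed class have a subsequence converging to a cycle in that class. Mass is lower semicontinuous under this convergence.
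- A $d$-cycle that is locally supported in a connected oriented $d$-manifold has constant multiplicity on it.
- The support of a minimizer has finite $\mathcal H^d$-measure, by the monotonicity formula.

Let $T$ be a minimizer in $a=\sum a_w[X_w]$. By Proposition 1, the smooth function
$$\mathbf M(g_*T)=\int u_{\vec T(x)}(g)\,d\|T\|(x)$$
is superharmonic on $K\backslash G$. Since $G$ is connected, $g_*T$ is homologous to $T$. So this function attains its minimum at $e$. The strong maximum principle gives
$$\mathbf M(g_*T)=\mathbf M(T)\qquad\text{for all } g\in G.\tag{5}$$

Put $S=\operatorname{spt}T$. The set $\{(k,x)\in K\times S: kx\in C^w\}$ is locally a product of a piece of $S$ with a manifold of dimension $\dim K-d_w$. If $d_w>d$, its projection to $K$ therefore has measure zero. Choose $k\in K$ so that $kS$ misses every $C^w$ with $d_w>d$.

We claim that $a_tkS$ eventually lies in any given neighbourhood of $M_d$. Suppose $y_j\to y$ in the compact set $kS$, $t_j\to\infty$, and $a_{t_j}y_j\to z$. A subsequence of these flow segments converges to a broken flow line from $y$ to $z$, through fixed points $x_{w_1},\dots,x_{w_r}$. Then $y\in C^{w_1}$, $z\in C_{w_r}$, and
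$$d\ge d_{w_1}\ge\dots\ge d_{w_r}.$$
So $z\in M_d$, which proves the claim.

By (5), a subsequence of $(a_jk)_*T$ converges to a cycle $T_\infty$ in the class $a$. It is supported in $M_d$, and $\mathbf M(T_\infty)\le\mathbf M(T)$. It has constant multiplicity on each open $d$-cell, and it has no mass on $M_{d-1}$. Thus $T_\infty=\sum b_wX_w$, and its homology class forces $b_w=a_w$. Hence
$$\|a\|=\mathbf M(T)\ge\sum|a_w|\operatorname{vol}X_w.$$
The reverse inequality is trivial.

The real norm of an integral class $a$ is $\lim_j\|ja\|/j$ [F3]. The case $\Lambda=\mathbb R$ follows by homogeneity and continuity. ∎

**Proof of the Corollary.** The sub-Grassmannians are the $X_\lambda$ with $\lambda$ rectangular, and $Sp(k)=X_{\{1,\dots,k\}}$. So part 1 follows from Theorems A and B.

For part 2, the comass is clearly at least the stated maximum. Conversely, let $\xi$ be a unit simple $d$-vector. The current $\psi\mapsto\int_K\psi(k_*\xi)\,dk$ has mass at most 1. It is closed, because invariant forms on a symmetric space are closed. By Theorem A, its class $\sum a_w[X_w]$ satisfies $\sum|a_w|\operatorname{vol}X_w\le1$. Finally, $\varphi(\xi)=\sum a_w\int_{X_w}\varphi$. ∎

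**Proof of (1).** Let $m_\alpha$ be the restricted root multiplicities and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. Write $x_w=w\cdot o$, with $w$ of minimal length in the Weyl group. Then $w^{-1}C_w=\exp(V_w)\cdot o$, where $V_w\subset\mathfrak v$ is the sum of the root spaces for $-\alpha$ with $\alpha>0$ and $w\alpha<0$.

The plane $V_w\subset T_oM$ is $AN$-stable. So if $\bar n\in Ke^{H(\bar n)}N$, the Jacobian of $\bar n$ on $V_w$ is $e^{-(\rho-w^{-1}\rho)(H(\bar n))}$.

The Gindikin–Karpelevich formula [He, Ch. IV, §6] states, for our reduced root systems and with Lebesgue measures, that
$$\int_{\exp V_w}e^{-(\mu+\rho)(H(\bar n))}d\bar n=\prod_{\alpha>0,\ w\alpha<0}\ \int_{\bar N_\alpha}e^{-(\mu+m_\alpha\alpha/2)(H(\bar n))}d\bar n,$$
provided $\langle\mu,\alpha\rangle>0$ for these $\alpha$. Take $\mu=-w^{-1}\rho$. On the root subgroup $\bar N_\alpha$ we have $e^{\alpha(H(\exp x))}=1+|x|^2/4R^2$, where $R$ is the radius of the corresponding root sphere. Put $\gamma=-w\alpha$ and $s=\langle\rho,\gamma\rangle/\langle\gamma,\gamma\rangle$. The factor belonging to $\alpha$ is then
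$$(2R\sqrt\pi)^{m_\alpha}\,\frac{\Gamma(s)}{\Gamma(s+m_\alpha/2)} .$$

For the Grassmannian, $m_\alpha=4$, $R=\frac12$, and $s$ is twice the height of $\gamma$. These heights are the hook lengths of $\lambda$.

For $Sp(n)$ we have $\rho=\sum(4i-1)\epsilon_i$. For each $i\in I$ there is one long root $\gamma=2\epsilon_i$, with $m_\alpha=3$ and $R=1$. For each $j<i$ there is also one short root, with $m_\alpha=4$ and $R=\sqrt2$. It is $\epsilon_i+\epsilon_j$ if $j\in I$, and $\epsilon_i-\epsilon_j$ otherwise. ∎

## 5. Proof of Theorem B

Now $M=G_p(\mathbb H^{p+q})$ or $Sp(n)$. We view $\mathfrak v_{\mathbb C}$ as a space of quadratic polynomials. For $Sp(n)$ it consists of all quadrics in $2n$ variables $z_i$. For the Grassmannian there are two sets of variables, of sizes $2p$ and $2q$, and each monomial contains one variable from each set. This model has the following properties.

- The algebra $(\mathfrak g_0)_{\mathbb C}$ acts through the derivations $z_j\partial_i$, with $i$ and $j$ in the same set.
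- The space $\mathcal E_{\mathbb C}$ is the kernel of multiplication from $S^2\mathfrak v_{\mathbb C}$ to quartic polynomials.
- The variables come in consecutive *twin* pairs $\{i,\bar i\}$, one for each quaternionic coordinate.
- The $A$-weight spaces $\mathfrak v_\alpha$ complexify to the products $\langle z_i,z_{\bar i}\rangle\cdot\langle z_j,z_{\bar j}\rangle$.

Each $\mathfrak v_\alpha$ carries exactly one quadratic relation up to scale, namely
$$(z_iz_j)(z_{\bar i}z_{\bar j})=(z_iz_{\bar j})(z_{\bar i}z_j),\tag{6}$$
where $j=i$ if $\dim\mathfrak v_\alpha=3$. This relation is invariant under the diagonal unit quaternions, which act irreducibly on $\mathfrak v_\alpha$. So it is a multiple of $\Pi_{\mathfrak v_\alpha}$.

Call an $N$-stable sum of spaces $\mathfrak v_\alpha$ a *staircase*. Order the variables so that the index pairs of the monomials *missing* from a staircase form a down-set. This down-set is a union of $2\times2$ blocks.

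### 5.1. Tangent planes

**Lemma 2.** *If $\Pi_{lV}\in\mathcal E$ for all $l\in L$, then $V$ is an $L$-translate of a staircase.*

**Proof.** Let $\mathcal Z$ be the closed, $L$-invariant set of $d$-planes with this property.

The closure of $LV$ contains a plane $V_0$ fixed by $A(N\cap L)$. To see this, note that a one-parameter group with real eigenvalues has convergent orbits in projective space, so it has a fixed point in every nonempty closed invariant set. Apply this along a chain of normal subgroups with one-dimensional quotients.

Write $V_0=\bigoplus V_\alpha$ with $V_\alpha\subset\mathfrak v_\alpha$. The tensors $\Pi_{V_\alpha}$ have distinct $A$-weights, so each lies in $\mathcal E$. By uniqueness of (6), $V_\alpha$ is $0$ or $\mathfrak v_\alpha$. Thus $V_0$ is a staircase.

Let $\mathcal T\subset\operatorname{Hom}(V_0,\mathfrak v/V_0)$ be the common kernel of the differentials at $V_0$ of the maps $V'\mapsto\Pi_{lV'}\bmod\mathcal E$, for $l\in L$. It suffices to prove that $\mathcal T=T_{V_0}(LV_0)$. The implicit function theorem then gives $\mathcal Z=LV_0$ near $V_0$, and hence $V\in LV_0$.

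Represent $\psi\in\mathcal T$ as a map $V_0\to V_0^\perp$. Let $x_{\alpha,s}$ be orthonormal bases of the spaces $\mathfrak v_\alpha\subset V_0$. The condition for $l=a\in A$ says that the quartic
$$\sum_\alpha a^{-2\alpha}\sum_s x_{\alpha,s}\,\psi(x_{\alpha,s})$$
vanishes. Since $a$ is arbitrary, each inner sum vanishes. By (6), for $z_iz_j$ in $(V_0)_{\mathbb C}$,
$$z_{\bar i}z_{\bar j}\,\psi(z_iz_j)+z_iz_j\,\psi(z_{\bar i}z_{\bar j})=z_{\bar i}z_j\,\psi(z_iz_{\bar j})+z_iz_{\bar j}\,\psi(z_{\bar i}z_j).$$
If $j\ne\bar i$, this puts $\psi(z_iz_j)$ in the ideal $(z_i,z_j)$. Taking $j=i$ gives $z_iz_{\bar i}\,\psi(z_iz_{\bar i})\in(z_i^2,z_{\bar i}^2)$, so also $\psi(z_iz_{\bar i})\in(z_i,z_{\bar i})$. Thus $\psi$ changes only one variable of a monomial.

The space $\mathcal T_{\mathbb C}$ is stable under the stabilizer of $(V_0)_{\mathbb C}$ in $(\mathfrak g_0)_{\mathbb C}$. This stabilizer contains all $z_i\partial_i$ and all $z_i\partial_{\bar i}$. For any $b,c$ in the same set, it also contains at least one of $z_b\partial_c$ and $z_c\partial_b$. So $\mathcal T_{\mathbb C}$ is spanned by weight vectors of the full diagonal torus. By the previous paragraph, all its weights have the form $\epsilon_j-\epsilon_i$.

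Let $\psi\ne0$ have weight $\epsilon_j-\epsilon_i$, and put $D=z_j\partial_i$. Let
$$J=\{c:\ z_iz_c\in (V_0)_{\mathbb C},\ z_jz_c\notin (V_0)_{\mathbb C}\}.$$
This is a nonempty union of twin pairs, and $j\ne\bar i$. The map $\psi$ is determined by numbers $t_c$, for $c\in J$, with $\psi(z_iz_c)=t_cD(z_iz_c)$.

Take distinct $b,c\in J$ such that $b\ne i$, $c\ne j$, and $D'=z_b\partial_c$ preserves $(V_0)_{\mathbb C}$. Then $[D',D]=0$. Also $[D',\psi]=0$, because $\epsilon_j+\epsilon_b-\epsilon_i-\epsilon_c$ is not a weight of $\mathcal T_{\mathbb C}$. Evaluating on $z_iz_c$ gives $t_b=t_c$.

This applies, in one order or the other, to any two elements of $J\setminus\{i,j\}$. It applies to $(b,c)=(\bar i,i)$ if $i\in J$, and to $(b,c)=(j,\bar j)$ if $j\in J$. So all $t_c$ agree, and $\psi$ is induced by a multiple of $D$. Hence $\mathcal T=T_{V_0}(LV_0)$. ∎

### 5.2. Rigidity

The next lemma is a quaternionic version of Schubert rigidity in Hermitian symmetric spaces, due to Walters, Bryant, Hong and Robles–The (see [RT]). We give a direct proof.

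**Lemma 3.** *Let $\Sigma\subset M$ be a smooth $d$-manifold whose tangent planes are $G$-translates of staircases. Then $\Sigma$ is locally contained in a $G$-translate of $M_d$.*

**Proof.** There are finitely many staircases. Each has a compact $G$-orbit in the Grassmann bundle, since it is fixed by $AN$. So locally $\Sigma$ has a smooth lift to $G$ carrying one fixed staircase to $T\Sigma$. Let $O$ be the down-set of its missing index pairs.

Regard $\mathbb H^{p+q}$, or $\mathbb H^{n,n}$, as a complex vector space $U$. A point of $\Sigma$ is a subspace $E\subset U$, with annihilator $E^\circ\subset U^*$. The lift gives frames $e_i$ of $E$ and $f_c$ of $E^\circ$, in which twin vectors span quaternionic lines. For $Sp(n)$, the Hermitian form induces a complex symplectic form $\omega$ on $U$, and we take $f_i=\omega(e_i,\cdot)$.

The complex 1-forms $x_{ci}=f_c(de_i)$ vanish for $(c,i)\in O$, and these equations define $T\Sigma$. The other $x_{ci}$ are linearly independent, except that $x_{ci}=x_{ic}$ for $Sp(n)$. Put
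$$R_c=\operatorname{span}_j\{x_{cj}\},\qquad R^i=\operatorname{span}_b\{x_{bi}\}.$$
For $(c,i)\in O$ we have $R_c\cap R^i=0$, except possibly when $M=Sp(n)$ and $c=i$.

*Step 1: for $(c,i)\in O$, the tensor $\Omega_{ci}(X,Y)=df_c(X)\big(de_i(Y)\big)$ vanishes.*

It is symmetric, because $dx_{ci}=0$. Choose vectors $h_b$ with $f_c(h_b)=\delta_{cb}$. Write $de_i=\sum_j\alpha_{ji}e_j+\sum_b x_{bi}h_b$ and $\gamma_{cb}=df_c(h_b)$. Then
$$\Omega_{ci}=-\sum_{j:\,(c,j)\notin O} x_{cj}\otimes\alpha_{ji}+\sum_{b:\,(b,i)\notin O}\gamma_{cb}\otimes x_{bi}.\tag{7}$$
We claim that each $\alpha_{ji}$ occurring in (7) lies in $R^i$.

Suppose first that $M=Sp(n)$ and $c\in\{i,\bar i\}$. Then $\Omega_{ii}=\omega(de_i,de_i)$ is both skew and symmetric, so it vanishes. Formula (7) for $\Omega_{ii}$ gives the claim.

In all other cases, work modulo $R^i$. Symmetry of $\Omega_{ci}$ and $\Omega_{\bar ci}$ gives
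$$\sum_jx_{cj}\wedge\alpha_{ji}\equiv0,\qquad\sum_jx_{\bar cj}\wedge\alpha_{ji}\equiv0,$$
with the same range of $j$. By Cartan's lemma, $\alpha_{ji}\in (R_c\cap R_{\bar c})+R^i$. The intersection $R_c\cap R_{\bar c}$ is zero unless $M=Sp(n)$ and $x_{c\bar c}\ne0$. In that case $\alpha_{ji}\equiv t_jx_{c\bar c}$. The first equation gives $t_j=0$ for $j\ne\bar c$, and the second gives $t_j=0$ for $j\ne c$. This proves the claim.

Interchanging the roles of $e$ and $f$ gives $\gamma_{cb}\in R_c$. So $\Omega_{ci}$ is a symmetric element of $R_c\otimes R^i$. It vanishes when $R_c\cap R^i=0$, and the remaining case $\Omega_{ii}$ was treated above.

*Step 2: construction of constant subspaces.*

Let $(c_0,i_0)$ be a maximal element of $O$. Both indices are even. Put
$$E_1=\langle e_i:i\le i_0\rangle,\qquad W=E_1+\langle de_i(X):i\le i_0,\ X\in T\Sigma\rangle .$$
Define $E_1'\subset W'\subset U^*$ in the same way from the $f_c$ with $c\le c_0$. These are quaternionic subspaces, and $W'$ annihilates $W$ by Step 1.

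Take $i=i_0$ and $c=c_0-1$, so that $R_c\cap R^i=0$. By maximality, the vectors $de_i(X)$ span a space of dimension $\dim E^\circ-c_0$ modulo $E$. Likewise the $df_c(X)$ span a space of dimension $\dim E-i_0$ modulo $E^\circ$. Hence $\dim W+\dim W'\ge\dim U$.

Equality must hold. It follows that $W$ is a smooth bundle, with
$$W'=W^\circ,\qquad W\cap E=E_1,\qquad W'\cap E^\circ=E_1'.$$
Moreover, $W/E_1$ is spanned by the $de_i(X)$, and $W'/E_1'$ by the $df_c(X)$.

Let $S_Y:W\to U/W$ be the derivative of $W$ in the direction $Y$. It kills $E_1$, and its image is annihilated by $E_1'$. For coordinate vector fields, Step 1 gives $f_c(\partial_Y\partial_Ze_i)=0$. So
$$\Psi(X,Y,Z):=df_c(X)\big(S_Y\,de_i(Z)\big)=-f_c(\partial_X\partial_Y\partial_Ze_i)$$
is totally symmetric.

If $R^i$ annihilates $Z\in T\Sigma\otimes\mathbb C$, then $de_i(Z)\in W\cap E=E_1$, so $\Psi=0$. Similarly, $\Psi=0$ if $R_c$ annihilates $X$. Since $R_c\cap R^i=0$, symmetry forces $\Psi\equiv0$. Therefore $S=0$, and $W$ is locally constant.

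*Step 3: conclusion.*

As $(c_0,i_0)$ ranges over the maximal elements of $O$, the constant spaces $W$ form a flag. For $Sp(n)$ this flag is self-dual, because $O$ is symmetric. So its stabilizer $Q\subset G$ is parabolic, and contains some $gNg^{-1}$.

For $D\in\operatorname{Lie}Q$ and $(c,i)\in O$ we have $f_c(De_i)=0$. Hence the $Q$-orbit of every point of $\Sigma$ has dimension at most $d$. Every cell $gC_w$ meeting $\Sigma$ therefore has dimension at most $d$. ∎

### 5.3. End of the proof

The listed cycles minimize, by Theorem A. Conversely, let $T\ne0$ be a minimizer, with $d>0$. Its singular set $\operatorname{Sing}T$ is closed and has Hausdorff dimension at most $d-2$. This is due to Almgren over $\mathbb Z$ [Al, DS] and to Federer mod 2 [F2]. The regular part is a minimal submanifold, and hence is real analytic.

By (5), $\int\Delta u_{\vec T(x)}(g)\,d\|T\|=0$ for every $g$. The integrand is nonpositive, and it is continuous on the regular part. So it vanishes there for every $g$. By Proposition 1 and Lemmas 2 and 3, the regular part shares an open subset with some $d$-cell $C=gC_w$. Since $AN$ preserves $C_w$, we may take $g=k\in K$.

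The set $C\setminus\operatorname{Sing}T$ is connected. By analytic continuation it lies in the regular part of $T$, where $T$ has a constant multiplicity $\mu\ne0$ along it. Thus
$$\mathbf M(T-\mu\,kX_w)=\mathbf M(T)-|\mu|\operatorname{vol}X_w .$$
It follows that $T-\mu\,kX_w$ minimizes in its own class.

After finitely many repetitions, $T=\sum_j\mu_jk_jX_{w_j}$ with $\mathbf M(T)=\sum_j|\mu_j|\operatorname{vol}X_{w_j}$. Comparison with Theorem A gives $\sum_{w_j=w}|\mu_j|=|a_w|$ for every $w$. This is the stated form. ∎

## 6. Proof of Theorem C

We use Lê's integral-geometric method [Le]. Put $\beta=\dim_{\mathbb R}\mathbb F$ and $Y=G_k(\mathbb F^{k+m})$. By duality we may assume $k\ge4m$.

**Reduction to a determinant inequality.** Fix a subspace $F_0\subset\mathbb F^{p+q}$ of dimension $q+k-m$, and let
$$S=\{E:\dim(E\cap F_0)\ge k\}.$$
This is a Schubert variety of real codimension $\beta km$. The normal spaces of its top stratum are all congruent to the block $V_0=\mathbb F^{k\times m}\subset\mathbb F^{p\times q}$. Almost every translate of $S$ meets $Y$ transversally in one point. So every translate meets every mod 2 cycle homologous to $Y$.

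Let $Z$ be $Y$ or a minimizer in its class. Almost every translate of $S$ meets $Z$ only at regular points of both. The Poincaré formula [Ho] gives, with a constant $C>0$ independent of $Z$,
$$\int\#(Z\cap gS)\,dg=C\int_Z\Phi(T_xZ),\qquad \Phi(V)=\mathbb E\,\big|\det\nolimits_{\mathbb R}(V\ni X\mapsto AXB)\big| .$$
Here $dg$ is Haar probability measure on the orthogonal or unitary group. The matrices $A\in\mathbb F^{k\times p}$ and $B\in\mathbb F^{q\times m}$ are independent standard Gaussians.

The left side is at least 1, and equals 1 for $Y$. So it suffices to prove $\Phi(V)\le\Phi(V_0)$ for every real subspace $V$ of dimension $\beta km$.

**Averaging over $A$.** This step is Lê's argument. Let $V'\subset\mathbb F^{p\times m}$ have real dimension $\beta km$, and let $a_j$ be the rows of $A$. Put
$$V_j=\{X\in V':a_iX=0\text{ for all }i>j\}.$$
Unless $\det(X\mapsto AX)$ vanishes on $V'$, we have $\dim V_j=\beta jm$. The absolute determinant is then the product of the Jacobians of $X\mapsto a_jX$ on $V_j$.

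By the arithmetic–geometric mean inequality, the $j$-th Jacobian is at most $(a_j\sigma_ja_j^*)^{\beta m/2}$. Here $\sigma_j=\frac1{\beta m}\sum XX^*$, summed over an orthonormal basis of $V_j$. We have $0\le\sigma_j\le I$ and $\operatorname{tr}\sigma_j=j$.

The expectation over $a_j$ is largest when $\sigma_j$ is a projection. This follows from convexity if $\beta m\ge2$, and $\sigma_j$ is already a projection if $\beta m=1$. Integrate over $a_1,\dots,a_k$ in turn. The expected absolute determinant is at most its value $\kappa$ for $V'=\mathbb F^{k\times m}$, where every step is an equality.

**Averaging over $B$.** Put $R=\frac1{\beta k}\sum X^*X$, summed over an orthonormal basis of $V$. Then $\operatorname{tr}R=m$. Let $b=(B^*RB)^{1/2}$. If $b$ is singular, the determinant defining $\Phi$ vanishes. Otherwise $X\mapsto XBb^{-1}$ has squared Hilbert–Schmidt norm $\dim V$ on $V$, so its Jacobian is at most 1. With $\alpha=\beta k/2$, we obtain
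$$\Phi(V)\le\kappa\,s(R),\qquad s(R):=\mathbb E\det(B^*RB)^{\alpha}.$$
Equality holds for $V_0$, where $R$ is the rank $m$ projection $I_m$. The next lemma completes the proof.

**Lemma 4.** *If $k\ge4m$, $R\ge0$ and $\operatorname{tr}R=m$, then $s(R)\le s(I_m)$.*

**Proof.** Let $R$ be a maximizer, of rank $r\ge m$, and restrict to its range $\mathbb F^r$. If $r=m$, then $s(R)=(\det R)^\alpha s(I_m)\le s(I_m)$. Suppose $r>m$. Let $\theta>0$ be the least eigenvalue of $R$, with unit eigenvector $u$.

Let $\Pi$ be the projection onto the range of $R^{1/2}B$. Let $\mathbb E'$ be the normalized expectation weighted by $\det(B^*RB)^\alpha$. Compare $R$ with $R^{1/2}(I+tH)R^{1/2}$, for Hermitian $H$ and small $t$. Maximality and homogeneity give
$$\mathbb E'\det(I+t\Pi H\Pi)^\alpha\le\big(1+\tfrac tm\operatorname{tr}RH\big)^{\alpha m}.$$
At first order, $\mathbb E'\Pi=R$. At second order,
$$\mathbb E'\big[\alpha(\operatorname{tr}\Pi H)^2-\operatorname{tr}(\Pi H\Pi H)\big]\le\big(\alpha-\tfrac1m\big)(\operatorname{tr}RH)^2.$$
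Take $H=uv^*+vu^*$, and sum over a real orthonormal basis $v$ of $\mathbb F^r$. This yields
$$\big(4\alpha-2(\beta m+2-\beta)\big)\theta\le4\big(\alpha-\tfrac1m\big)\theta^2,\qquad\text{so}\qquad\theta\ge\frac{\beta(k-m+1)-2}{\beta k-2/m}.$$
For $m=1$ this says $\theta\ge1$, which contradicts $r>1$. For $m\ge2$, put $c=k/m\ge4$. The bound implies $c\theta\ge c-\frac43$. This is immediate if $m\ge3$ or $\beta=2$. If $m=2$ and $\beta=1$, it follows from $k\theta\ge k-2-\frac2{k-1}$.

The product of the $m$ largest eigenvalues of $R$ is at most $(1-(r-m)\theta/m)^m\le e^{-(r-m)\theta}$. Hence
$$s(R)\le e^{-\alpha(r-m)\theta}s(I_r).$$
By Gram–Schmidt, $s(I_r)=\prod_{j=r-m+1}^r\mu_j$, where $\mu_j$ is a fixed multiple of $\Gamma(\beta(j+k)/2)/\Gamma(\beta j/2)$. We have
$$(\log\Gamma)''(x)=\sum_{i\ge0}(x+i)^{-2}\le(x-\tfrac12)^{-1}\qquad (x>\tfrac12).$$
This gives $\frac d{dj}\log\mu_j\le\frac\beta2\log\big(1+\frac k{j-1}\big)$ for real $j>1$. So for $j\ge1$,
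$$\log\frac{\mu_{j+m}}{\mu_j}\le\frac\beta2\int_0^m\log\Big(1+\frac kx\Big)dx=\frac{\beta m}2h(c),\qquad h(c)=(c+1)\log(c+1)-c\log c .$$
Combining these estimates,
$$\log\frac{s(R)}{s(I_m)}\le(r-m)\frac{\beta m}{2}\Big(h(c)-c+\frac43\Big).$$
The right side is negative, since $h(4)<2.51<\frac83$ and $h'<1$ on $[4,\infty)$. This contradicts maximality. ∎
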